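\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}

\title{A uniform maximal theorem for convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bourgain's circular maximal theorem is extended to every convex plane curve, with arclength weighted by the square root of the curvature. No smoothness, monotonicity or finite type hypothesis is imposed, the full range $p>2$ is obtained and the constant does not depend on the curve. For other powers of the curvature the range of $p$ is determined up to an endpoint. Slicing gives a corresponding theorem for convex hypersurfaces weighted by their mean curvature. An appendix contains the local smoothing estimate for $C^{1,1}$ curves used in the proof.
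\end{abstract}

\paragraph{0. Introduction.} The circular maximal theorem of Bourgain \cite{Bourgain}, which is the planar counterpart of Stein's spherical maximal theorem \cite{Stein}, states that for $p>2$
\begin{equation*}
\bigg\| \sup_{t>0} \int_{S^1} |f(\,\cdot\, - ty)| \,\ud\sigma(y) \bigg\|_{L^p(\R^2)} \leq C_p \|f\|_{L^p(\R^2)}.
\end{equation*}
It is shown below that the circle may be replaced by an arbitrary convex curve, with a constant independent of the curve, once arclength is suitably weighted. By a convex curve is meant the boundary $\Sigma$ of a convex body in $\R^2$. Its curvature $\kappa$ exists almost everywhere with respect to arclength $\ud\sigma$ and satisfies $\int_\Sigma \kappa\,\ud\sigma \leq 2\pi$. For $0 \leq \rho < 1$ define
\begin{equation*}
\M_\rho f(x) := \sup_{t>0} \int_\Sigma |f(x - ty)|\, \kappa(y)^\rho \,\ud\sigma(y),
\end{equation*}
so that $\M_0$ is the unweighted operator.

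The behaviour of $\M_0$ depends on the curve. Iosevich \cite{Iosevich} showed that for smooth curves of type $k$ it is bounded when $p>k$, and that this range is in general sharp. At an infinitely flat point every finite $p$ can fail. The use of a power of the curvature to compensate for such degeneracies goes back to Sogge and Stein \cite{SoggeStein} and to Cowling and Mauceri \cite{CowlingMauceri}. In the plane no power smaller than $1/2$ can restore the full range. Marletta \cite{Marletta} proved that $\M_{1/2}$ is bounded for all $p>2$ for a class of smooth convex curves with a flat point, subject to monotonicity and log-concavity hypotheses; see also \cite{Manna}. Lee and Oh \cite{LeeOh} recently obtained the optimal power for convex analytic hypersurfaces of finite type in $\R^3$, $\R^4$ and $\R^5$. All of these results require some control of the way in which the curvature vanishes.

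No such control is needed in planar Fourier restriction theory. With the weight $\kappa^{1/3}$, Sj\"olin's theorem \cite{Sjolin} (see also \cite{Oberlin}) holds for all $C^2$ convex curves with a single constant. The question answered here is whether Bourgain's theorem has a universal form of the same kind. The answer removes all the hypotheses other than convexity from Marletta's theorem on $\M_{1/2}$.

The usual approach \cite{MSS} is to prove that the part of the operator at frequency $\lambda$ decays like a power of $\lambda$. This is false uniformly over convex curves, because $\kappa$ may oscillate on arbitrarily fine scales. The argument below works instead with one level set $\{\M_{1/2}\chi_E > \alpha\}$ at a time. After a part of the curve of weight $O(\alpha)$ is discarded, what remains lies on a $C^{1,1}$ curve whose curvature is bounded above and below by powers of $\alpha$. Each remaining point has a long range of scales across which the mean value of the curvature does not double. On such a range the arithmetic--geometric mean inequality separates the rough weight from the set $E$. This leaves two terms. One has finite resolution and is controlled in $L^2$ with a logarithmic loss. The other has a piecewise constant weight and is controlled by local smoothing, where polynomial losses in $\alpha$ do no harm.

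Section 1 contains the main theorem, its proof and two corollaries. Section 2 treats convex hypersurfaces, and Section 3 shows that the exponents cannot be improved. The local smoothing estimate is proved in the appendix.

\paragraph{1. Weighted maximal theorem.} The main result is the following.

\begin{thm}\label{main} For each $p>2$ there is a constant $C_p$ such that
\begin{equation}\label{mainineq}
\|\M_{1/2} f\|_{L^p(\R^2)} \leq C_p \|f\|_{L^p(\R^2)} \qquad \textrm{for all $f \in C_c(\R^2)$}
\end{equation}
and for every convex curve $\Sigma$ contained in the unit disc.
\end{thm}

\begin{remark}
\begin{itemize}
\item[a)] The theorem has a linearly invariant form. Suppose $\Sigma$ is symmetric about the origin, with outer unit normal $\nu$. The centro-affine arclength $(\kappa/\langle y,\nu\rangle)^{1/2}\,\ud\sigma$ is preserved by $\mathrm{GL}(2,\R)$, and by John's theorem some linear image of $\Sigma$ satisfies $2^{-1/2} \leq \langle y,\nu\rangle \leq |y| \leq 1$. Hence the maximal operator formed with centro-affine arclength is bounded on $L^p$, $p>2$, with a constant depending only on $p$.
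\item[b)] By monotone convergence \eqref{mainineq} extends to non-negative lower semicontinuous functions. It follows that if $E \subset \R^2$ is a null set then, for almost every $x$, the set $\{y \in \Sigma : \kappa(y)>0,\ x-ty \in E\}$ has zero length for every $t>0$.
\end{itemize}
\end{remark}

In what follows $X \lesssim Y$ means $X \leq CY$ with $C$ an absolute constant, any further dependence being shown by subscripts. Dyadic intervals and squares are half-open. The theorem will be deduced from a distributional inequality for smooth graphs.

\begin{prop}\label{dist} Let $\phi \in C^\infty(\R)$ be convex with $|\phi(0)| \leq 3$ and $|\phi'| \leq 1$. Let $\gamma(s) := (s,\phi(s))$ and
\begin{equation*}
\M f(x) := \sup_{t>0} \int_{-1}^1 |f(x - t\gamma(s))|\,\phi''(s)^{1/2}\,\ud s.
\end{equation*}
If $E$ is a finite union of dyadic squares and $0 < u \leq 2$, then
\begin{equation*}
|\{\M\chi_E > u\}| \lesssim u^{-2} \log^{10}(4/u)\, |E|.
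\end{equation*}
\end{prop}

The proof has three ingredients. Call a convex function $\psi$ on $\R$ \emph{admissible} if $\psi'$ is locally Lipschitz and $|\psi| \leq 10$, $|\psi'| \leq 3$ on $[-1,1]$. For such $\psi$ write $\Gamma(s) := (s,\psi(s))$ and
\begin{equation*}
\A^w_\psi f(x,t) := \int_{-1}^1 f(x - t\Gamma(s))\, w(s)\,\ud s.
\end{equation*}
Fix a Schwartz function $b$ on $\R$ with $|b| \geq 1$ on $[1,2]$ and $\hat b$ supported in $[-1,1]$. For $\lambda = 2,4,8,\dots$ let $D_\lambda := \{\lambda/4 \leq |\xi| \leq 4\lambda\}$, and let $D_1 := \{|\xi| \leq 4\}$. If $\hat f$ is supported in $D_\lambda$, then $b(t)\A^w_\psi f(x,t)$ has Fourier transform
\begin{equation}\label{FT}
\hat f(\xi) \int_{-1}^1 \hat b\big(\tau + \xi\cdot\Gamma(s)\big)\, w(s)\,\ud s,
\end{equation}
which vanishes unless $|\tau| \lesssim \lambda$. Bernstein's inequality in $t$ therefore gives
\begin{equation}\label{bernstein}
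\Big\| \sup_{1 \leq t \leq 2} |\A^w_\psi f| \Big\|_{L^q(\R^2)} \lesssim \lambda^{1/q} \|b\,\A^w_\psi f\|_{L^q(\R^3)} \qquad (q = 2, 4).
\end{equation}
The same holds for finite sums of such averages.

The first ingredient is an $L^2$ estimate which requires no regularity of the weight.

\begin{lemma}\label{L2} Let $\psi$ be admissible and $|w| \leq (\psi'')^{1/2}$. If $\hat f$ is supported in $D_\lambda$, then
\begin{equation}\label{L2a}
\|b\,\A^w_\psi f\|_{L^2(\R^3)}^2 \lesssim \lambda^{-1}\log(2\lambda)\, \|f\|_2^2.
\end{equation}
If $\hat f$ is supported in $\{|\xi| \leq R\}$ with $R \geq 2$, then
\begin{equation}\label{L2b}
\Big\| \sup_{1 \leq t \leq 2} |\A^w_\psi f| \Big\|_2 \lesssim \log R\, \|f\|_2.
\end{equation}
\end{lemma}

\begin{proof} Fix $\xi \in D_\lambda$ and put $q(s) := 1 + |\xi\cdot\Gamma'(s)|$. Since $\xi\cdot\Gamma'$ is monotone, $[-1,1]$ splits into two intervals on which $\xi\cdot\Gamma$ is monotone. Hence
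\begin{equation*}
\int_{-1}^1 |\hat b(\tau + \xi\cdot\Gamma(s))|\, q(s)\,\ud s \lesssim 1 \qquad \textrm{for all $\tau \in \R$.}
\end{equation*}
By the Cauchy--Schwarz inequality and the substitution $v = \psi'(s)$,
\begin{equation*}
\int_\R \bigg| \int_{-1}^1 \hat b(\tau + \xi\cdot\Gamma(s))\, w(s)\,\ud s \bigg|^2 \ud\tau \lesssim \int_{-1}^1 \frac{\psi''(s)}{q(s)}\,\ud s \leq \int_{-3}^3 \frac{\ud v}{1 + |\xi_1 + \xi_2 v|}.
\end{equation*}
The last integral is $O(\lambda^{-1}\log(2\lambda))$, as one sees by treating the cases $|\xi_2| \geq |\xi|/10$ and $|\xi_2| < |\xi|/10$ separately. Now \eqref{L2a} follows from \eqref{FT} and Plancherel's theorem. For \eqref{L2b}, split $f$ into $O(\log R)$ Littlewood--Paley pieces, apply \eqref{bernstein} and \eqref{L2a} to each and sum using the Cauchy--Schwarz inequality.
\end{proof}

The second ingredient places most of the weight on a curve whose curvature is bounded above and below.

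\begin{lemma}\label{pinch} Let $\phi$ be as in Proposition \ref{dist} and $M \geq 2$. Let $G$ be the closed set of those $s \in [-1,1]$ for which
\begin{equation}\label{good}
M^{-1}|u-s| \leq |\phi'(u) - \phi'(s)| \leq M|u-s| \qquad \textrm{for all $u \in [-2,2]$.}
\end{equation}
Then
\begin{equation}\label{badmass}
\int_{[-1,1]\setminus G} \phi''(s)^{1/2}\,\ud s \lesssim M^{-1/2}.
\end{equation}
If $G$ is non-empty, there is an admissible $\psi$ such that $\psi = \phi$ and $\psi' = \phi'$ on $G$, and $N^{-1} \leq \psi'' \leq N$ almost everywhere on $\R$, where $N := 2M^3$.
\end{lemma}

\begin{proof} Let $B_+$ and $B_-$ be the unions of the open intervals $I \subset [-3,3]$ with $\int_I \phi'' > M|I|$ and $\int_I \phi'' < |I|/M$, respectively. These two sets cover $[-1,1]\setminus G$. Any finite family of intervals has a subfamily with the same union and overlap at most 2. Since $\int_\R \phi'' \leq 2$, it follows that $|B_+| \leq 4/M$ and $\int_{B_-} \phi'' \leq 12/M$. Applying the Cauchy--Schwarz inequality on each set gives \eqref{badmass}.

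Let $(s_1,s_2)$ be a bounded component of $\R \setminus G$, of length $d$. Let $\mu$ be the mass and $c$ the barycentre of the measure $\phi''\,\ud s$ on this interval. By \eqref{good} one has $M^{-1} \leq \mu/d \leq M$ and
\begin{equation*}
\mu\,(s_2 - c) = \int_{s_1}^{s_2} \big(\phi'(u) - \phi'(s_1)\big)\,\ud u \geq \frac{d^2}{2M}.
\end{equation*}
Thus $s_2 - c \geq d/(2M^2)$, and in the same way $c - s_1 \geq d/(2M^2)$. Define
\begin{equation*}
\psi'' := \frac{\mu}{d}\cdot\frac{s_2 - c}{c - s_1} \quad \textrm{on $(s_1,c)$}, \qquad \psi'' := \frac{\mu}{d}\cdot\frac{c - s_1}{s_2 - c} \quad \textrm{on $(c,s_2)$.}
\end{equation*}
Both values lie in $[N^{-1},N]$, and $\psi''$ has the same mass and barycentre on $(s_1,s_2)$ as $\phi''$. Put $\psi'' := \phi''$ on $G$, where $M^{-1} \leq \phi'' \leq M$, and $\psi'' := 1$ on the two unbounded components. Integrate twice, starting from the values of $\phi$ and $\phi'$ at $\min G$. Since the first two moments agree on every bounded component, $\psi = \phi$ and $\psi' = \phi'$ on $G$. Finally $|\psi'| \leq 1$ on the convex hull of $G$, and admissibility follows.
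\end{proof}

The third ingredient is a local smoothing estimate, proved in the appendix. The particular powers in it are unimportant.

\begin{prop}\label{smoothing} Let $N \geq 2$ and let $\psi$ be admissible with $N^{-1} \leq \psi'' \leq N$ almost everywhere on $\R$. Let $r \leq \delta \leq 1$ be powers of $2$, and let $w$ be constant on dyadic intervals of length $\delta$, with $|w| \leq 1$. Suppose $h$ is a finite linear combination of characteristic functions of dyadic squares and has mean zero on every dyadic square of side $r$. Then
\begin{equation*}
\Big\| \sup_{1 \leq t \leq 2} |\A^w_\psi h| \Big\|_4 \lesssim N^9 \log(2/r)\, (r/\delta)^{1/32}\, \|h\|_4.
\end{equation*}
\end{prop}

\begin{proof}[Proof (of Proposition \ref{dist})] It is enough to show that, for every integer $\ell \geq 1$ and $\alpha := 2^{-\ell}$,
\begin{equation}\label{goal}
\M\chi_E \lesssim \ell\alpha \quad \textrm{outside a set of measure $O(\ell^8\alpha^{-2}|E|)$.}
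\end{equation}
Indeed, if $C_0$ is the first implied constant in \eqref{goal}, take the least $\ell$ with $C_0\ell 2^{-\ell} \leq u$. Then $2^\ell \lesssim \ell/u$ and $\ell \lesssim \log(4/u)$, which gives the proposition.

Apply Lemma \ref{pinch} with $M := \alpha^{-2}$, so that $N = 2\alpha^{-6}$. By \eqref{badmass} the complement of $G$ contributes $O(\alpha)$ to $\M\chi_E$, so one may assume $G$ is non-empty.

\smallskip
\noindent\emph{Choice of scales.} Let $\theta := \alpha^{2000}$. For $j \geq 2$ and $s \in [-1,1)$ let $k_j(s)$ be the mean of $\phi''$ over the dyadic interval of length $\theta^j$ containing $s$. If $s \in G$, then $M^{-1} \leq k_j(s) \leq M$ by \eqref{good}. As $M^2 = 2^{4\ell}$, the sequence $k_j(s)$ cannot more than double $4\ell$ times in succession. Hence $G \cap [-1,1)$ is covered by the sets
\begin{equation*}
G_j := \{ s \in G \cap [-1,1) : k_{j+1}(s) \leq 2k_j(s) \}, \qquad 2 \leq j \leq 4\ell+1.
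\end{equation*}
To prove \eqref{goal} it therefore suffices to show, for each such $j$, that
\begin{equation}\label{goalj}
\M^{(j)}(x) := \sup_{t>0} \int_{G_j} \chi_E(x - t\gamma(s))\,\phi''(s)^{1/2}\,\ud s \lesssim \alpha
\end{equation}
outside a set of measure $O(\ell^7\alpha^{-2}|E|)$.

Fix $j$. Write $\delta := \theta^j$ and $\eta := \theta\delta = 2^{-L}$, noting that $L \lesssim \ell^2$. Let $G^*$ be the union of the dyadic intervals of length $\delta$ in $[-1,1)$ which meet $G$, and put
\begin{equation*}
w := k_j^{1/2}\chi_{G^*}, \qquad \tilde\phi(s) := \frac{1}{2\delta}\int_{s-\delta}^{s+\delta} \phi(u)\,\ud u.
\end{equation*}
Then $\tilde\phi$ is admissible and
\begin{equation}\label{wbounds}
w \leq \alpha^{-1}, \qquad w^2 \leq 2\tilde\phi'', \qquad \int_{-1}^1 w \lesssim 1.
\end{equation}
Every $s \in G^*$ lies within $\delta$ of some $s_0 \in G$. By \eqref{good} and Lemma \ref{pinch}, each of $\phi(s)$, $\tilde\phi(s)$ and $\psi(s)$ differs by $O(N\delta^2)$ from the value at $s$ of the tangent line to $\phi$ at $s_0$. Since $N\delta \leq N\theta^2 \leq \theta$,
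\begin{equation}\label{close}
|\phi - \tilde\phi| + |\psi - \tilde\phi| \lesssim \eta \qquad \textrm{on $G^*$.}
\end{equation}

\smallskip
\noindent\emph{Separation of the weight from the set.} For $m \in \Z$ let $\beta_m$ be the function whose value on each dyadic square $Q$ of side $2^m$ is $|E \cap Q|/|Q|$, and let
\begin{equation*}
g_m := (\beta_m + \alpha^2)^{1/2}.
\end{equation*}
Suppose $2^n \leq t \leq 2^{n+1}$, and put $m := n - L$ and $h_n := (\chi_E - \beta_m)/g_m$. For $s \in G_j$ the arithmetic--geometric mean inequality gives
\begin{equation}\label{amgm}
2\chi_E\,\phi''(s)^{1/2} \leq \frac{\phi''(s)}{w(s)}\, g_m + w(s)\,\frac{\chi_E}{g_m},
\end{equation}
where the functions on $\R^2$ are evaluated at $x - t\gamma(s)$.

Let $S_mF(y)$ denote the mean of $F$ over the disc $B(y,C_12^m)$, where $C_1$ is a sufficiently large absolute constant. Since $g_m$ is positive and constant on dyadic squares of side $2^m$,
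\begin{equation}\label{locconst}
g_m(y') \lesssim S_mg_m(y) \qquad \textrm{whenever $|y - y'| \leq (C_1-2)2^m$.}
\end{equation}
Consider the first term on the right of \eqref{amgm}. If $I$ is a dyadic interval of length $\eta$ which meets $G_j$, then $I \subset G^*$, the function $w$ is constant on $I$ and $\int_I \phi'' \leq 2w^2\eta$. By \eqref{close}, the points $t\gamma(s)$ and $t(u,\tilde\phi(u))$ are within $O(2^m)$ of one another for all $s,u \in I$. Using \eqref{locconst} and summing over $I$,
\begin{equation*}
\int_{G_j} \frac{\phi''(s)}{w(s)}\, g_m(x - t\gamma(s))\,\ud s \lesssim \A^w_{\tilde\phi} S_mg_m(x,t).
\end{equation*}
The second term is non-negative, and $\phi = \psi$ on $G$. Its integral over $G_j$ is thus at most $\A^w_\psi(\chi_E/g_m)(x,t)$. Now $\chi_E/g_m \leq g_m + h_n$, and $\A^w_\psi g_m \lesssim \A^w_{\tilde\phi}S_mg_m$ by \eqref{close} and \eqref{locconst}. Altogether,
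\begin{equation*}
\int_{G_j} \chi_E(x - t\gamma(s))\,\phi''(s)^{1/2}\,\ud s \lesssim \A^w_{\tilde\phi}S_mg_m(x,t) + |\A^w_\psi h_n(x,t)|.
\end{equation*}

Next use $g_m \leq g_n + |g_m - g_n|$. The quantity $\A^w_{\tilde\phi}S_mg_n(x,t)$ involves only values of $g_n$ within distance $O(2^n)$ of $x$. At such points $\beta_n \lesssim M_{\mathrm{HL}}\chi_E(x)$, where $M_{\mathrm{HL}}$ is the Hardy--Littlewood maximal operator. By \eqref{wbounds},
\begin{equation}\label{split}
\M^{(j)} \lesssim \alpha + (M_{\mathrm{HL}}\chi_E)^{1/2} + \sup_{n \in \Z} X_n + \sup_{n \in \Z} Y_n,
\end{equation}
where
\begin{equation*}
X_n := \sup_{2^n \leq t \leq 2^{n+1}} \A^w_{\tilde\phi}S_{n-L}|g_{n-L} - g_n|, \qquad Y_n := \sup_{2^n \leq t \leq 2^{n+1}} |\A^w_\psi h_n|.
\end{equation*}
The second term in \eqref{split} is at most $\alpha$ outside a set of measure $O(\alpha^{-2}|E|)$.

\smallskip
\noindent\emph{The terms $X_n$.} For $F \geq 0$ one has $S_{-L}F \lesssim F*\Phi$, where $\Phi \geq 0$ has integral $O(1)$ and $\hat\Phi$ is supported in $\{|\xi| \leq 2^L\}$. By \eqref{wbounds}, \eqref{L2b} and scaling,
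\begin{equation*}
\|X_n\|_2 \lesssim L\,\|g_{n-L} - g_n\|_2.
\end{equation*}
These norms are summed using the standard comparison of Hellinger distance with relative entropy. Let $\Psi(a) := (a + \alpha^2)\log(1 + a/\alpha^2) - a$. This function is convex, and $0 \leq \Psi(a) \leq a\Psi(1) \lesssim \ell a$ for $0 \leq a \leq 1$. The inequality $\log z \geq 2(1 - z^{-1/2})$ gives
\begin{equation*}
\Psi(a) - \Psi(a') - \Psi'(a')(a - a') \geq \big( (a + \alpha^2)^{1/2} - (a' + \alpha^2)^{1/2} \big)^2.
\end{equation*}
Take $a = \beta_{n-L}$ and $a' = \beta_n$ and integrate over $\R^2$. The term containing $\Psi'$ has integral zero over each dyadic square of side $2^n$. Hence
\begin{equation*}
\|g_{n-L} - g_n\|_2^2 \leq Z_{n-L} - Z_n, \qquad \textrm{where } 0 \leq Z_n := \int_{\R^2} \Psi(\beta_n) \lesssim \ell|E|.
\end{equation*}
The sum over $n$ telescopes along each residue class modulo $L$, and so
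\begin{equation}\label{Xbound}
\Big\|\sup_n X_n\Big\|_2^2 \leq \sum_n \|X_n\|_2^2 \lesssim L^3\ell\,|E| \lesssim \ell^7|E|.
\end{equation}

\smallskip
\noindent\emph{The terms $Y_n$.} With $m = n - L$ as before, write
\begin{equation*}
h_n = \sum_{i \geq 0} h_{n,i}, \qquad h_{n,i} := \frac{\beta_{m-i-1} - \beta_{m-i}}{g_m}.
\end{equation*}
The sum is finite because $E$ is a finite union of dyadic squares. As $g_m$ is constant on dyadic squares of side $2^m$, the function $h_{n,i}$ has mean zero on each dyadic square of side $2^{m-i}$. Rescale by $2^n$ and apply Proposition \ref{smoothing} with the weight $\alpha w$ and $r = 2^{-i}\eta$. This gives
\begin{equation*}
\|Y_n\|_4 \lesssim \alpha^{-1}N^9 \sum_{i \geq 0} (L + i)(2^{-i}\theta)^{1/32}\, \|h_{n,i}\|_4.
\end{equation*}
Since $g_m \geq \alpha$, and since the differences $\beta_{m-1} - \beta_m$ are orthogonal and bounded by 1, one has $\sum_n \|h_{n,i}\|_4^4 \leq \alpha^{-4}|E|$ for each $i$. By Minkowski's inequality,
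\begin{equation}\label{Ybound}
\Big\|\sup_n Y_n\Big\|_4 \lesssim \alpha^{-2}N^9L\,\theta^{1/32}|E|^{1/4} \lesssim \ell^2\alpha^{6}|E|^{1/4} \lesssim \alpha|E|^{1/4}.
\end{equation}
Chebyshev's inequality, together with \eqref{split}, \eqref{Xbound} and \eqref{Ybound}, now yields \eqref{goalj}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})] First let $\phi$ be as in Proposition \ref{dist}. The Cauchy--Schwarz inequality gives $\|\M f\|_\infty \leq 2\|f\|_\infty$. Integrating the distributional inequality therefore shows $\|\M\chi_E\|_p \lesssim_p |E|^{1/p}$ for every $p>2$. By monotone convergence the same holds for all open sets $E$, and in particular for the level sets $\{|f|>u\}$ of a function $f \in C_c(\R^2)$. Hence $\|\M f\|_p \lesssim_p \|f\|_{L^{p,1}}$ for all $p>2$. Marcinkiewicz interpolation with the $L^\infty$ bound gives $\|\M f\|_p \lesssim_p \|f\|_p$ in the same range.

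A convex curve in the unit disc is the union of four arcs, each of which is, after a rotation, part of the graph over $[-1,1]$ of a convex function $\phi$ on $\R$ with $|\phi(0)| \leq 2$ and $|\phi'| \leq 1$. On such an arc $\kappa^{1/2}\,\ud\sigma \leq (\phi'')^{1/2}\,\ud s$, where $\phi''$ is the pointwise derivative. Standard mollifications $\phi_\epsilon$ satisfy the hypotheses of Proposition \ref{dist}, converge uniformly to $\phi$ and satisfy $\phi_\epsilon'' \to \phi''$ almost everywhere. For continuous $f$, Fatou's lemma bounds the maximal function for $\phi$ pointwise by the lower limit of those for $\phi_\epsilon$. A second application of Fatou's lemma completes the proof.
\end{proof}

The remaining powers of the curvature are handled by H\"older's inequality.

\begin{cor}\label{powers} Let $0<\rho<1$ and $p > \max\{1/\rho,\, 1/(1-\rho)\}$. Then $\|\M_\rho f\|_p \lesssim_{p,\rho} \|f\|_p$ for all $f \in C_c(\R^2)$ and every convex curve in the unit disc.
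\end{cor}

\begin{proof} Let $a := \frac12\max\{1/\rho,\, 1/(1-\rho)\} \geq 1$. Then $\kappa^\rho = (\kappa^{1/2})^{1/a}\,\omega^{1-1/a}$, where $\omega = 1$ if $\rho \leq 1/2$ and $\omega = \kappa$ if $\rho > 1/2$. In either case $\int_\Sigma \omega\,\ud\sigma \leq 2\pi$. Hence $\M_\rho f \lesssim (\M_{1/2}|f|^a)^{1/a}$, and Theorem \ref{main} applies because $p/a > 2$.
\end{proof}

There is also a criterion for the unweighted operator.

\begin{cor}\label{unweighted} Let $\Sigma$ be a convex curve and $q>2$. If $\int_\Sigma \kappa^{-1/(q-2)}\,\ud\sigma < \infty$, then $\M_0$ is bounded on $L^p(\R^2)$ for all $p>q$.
\end{cor}

\begin{proof} After a dilation $\Sigma$ lies in the unit disc. By H\"older's inequality,
\begin{equation*}
\M_0 f \leq \big(\M_{1/2}|f|^{q/2}\big)^{2/q} \bigg(\int_\Sigma \kappa^{-1/(q-2)}\,\ud\sigma\bigg)^{1-2/q}. \qedhere
\end{equation*}
\end{proof}

A smooth convex curve of type $k$ satisfies this hypothesis for every $q>k$, so Iosevich's range $p>k$ is recovered for such curves.

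\paragraph{2. Results in higher dimensions.} Because the constant in Corollary \ref{powers} does not depend on the curve, the estimate can be averaged over the planar sections of a convex body. Slicing arguments of this kind are used for Fourier restriction in \cite{Nicola, Hickman}.

Let $\Omega \subset \R^n$, $n \geq 3$, be a convex body. By Alexandrov's theorem $\partial\Omega$ has a non-negative second fundamental form $\mathrm{II}$ at almost every point. Let $H$ denote its trace.

\begin{thm}\label{higher} Suppose $B(0,r) \subset \Omega \subset B(0,1)$, $0<\rho<1$ and $p > \max\{1/\rho,\, 1/(1-\rho)\}$. Then
\begin{equation*}
\bigg\| \sup_{t>0} \int_{\partial\Omega} |f(\,\cdot\, - ty)|\, H(y)^\rho\,\ud\sigma(y) \bigg\|_{L^p(\R^n)} \lesssim_{n,p,\rho,r} \|f\|_{L^p(\R^n)}
\end{equation*}
for all $f \in C_c(\R^n)$.
\end{thm}

\begin{proof} In this proof constants may depend on $n$, $p$, $\rho$ and $r$. For a two-dimensional subspace $P$ let $\Sigma_P := \partial\Omega \cap P$, with curvature $\kappa_P$ and arclength $\ud\sigma_P$.

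Let $y \in \partial\Omega$ be a point of twice differentiability with outer unit normal $\nu$, and put $\omega := y/|y|$, so that $\omega\cdot\nu \geq r$. For a unit vector $e \perp \omega$ let $P$ be the span of $\omega$ and $e$. The vector
\begin{equation*}
\tilde e := e - \frac{e\cdot\nu}{\omega\cdot\nu}\,\omega
\end{equation*}
is tangent to $\Sigma_P$ at $y$. The map $e \mapsto \tilde e$ extends to a linear isomorphism of $\omega^\perp$ onto $\nu^\perp$, and both it and its inverse have norm $O(1)$. Meusnier's formula gives $\kappa_P(y) \gtrsim \mathrm{II}(\tilde e,\tilde e)$. The right-hand side is a non-negative quadratic form in $e$ whose norm is comparable to $H(y)$. The mean of $\kappa_P(y)^\rho$ over $e$ is therefore $\gtrsim H(y)^\rho$.

The rotation-invariant probability measure on pairs $(P,\omega)$ with $\omega \in P \cap S^{n-1}$ can be generated by choosing either $\omega$ or $P$ first. Moreover, radial projection is bi-Lipschitz on $\partial\Omega$ and on each $\Sigma_P$. It follows that for $F \geq 0$
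\begin{equation*}
\int_{\partial\Omega} F\,H^\rho\,\ud\sigma \lesssim \int \bigg(\int_{\Sigma_P} F\,\kappa_P^\rho\,\ud\sigma_P\bigg)\,\ud P.
\end{equation*}
For fixed $P$, the maximal operator associated to $\Sigma_P$ acts separately on each translate of $P$. By Corollary \ref{powers} and Fubini's theorem it is bounded on $L^p(\R^n)$, uniformly in $P$. Minkowski's inequality finishes the proof.
\end{proof}

The proof of Corollary \ref{unweighted} applies unchanged. Thus, if $0$ is an interior point of $\Omega$ and $H^{-1/(q-2)}$ is integrable on $\partial\Omega$, the unweighted maximal operator is bounded for $p>q$. If $H$ is bounded below it is bounded for all $p>2$. For convex hypersurfaces surrounding the origin, this removes the smoothness assumption from Sogge's theorem \cite{Sogge} on hypersurfaces with one non-vanishing principal curvature.

\paragraph{3. Optimality of the exponents.} The next result shows that $1/2$ is the only power of the curvature for which Theorem \ref{main} holds.

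\begin{prop}\label{sharp}
\begin{itemize}
\item[i)] If $0<\rho \leq 1/2$, there is a convex curve for which $\M_\rho$ is unbounded on $L^p$ for every $1 \leq p \leq 1/\rho$.
\item[ii)] If $1/2<\rho<1$ and $1 \leq p<1/(1-\rho)$, the norm of $\M_\rho$ on $L^p$ is not bounded uniformly over convex curves in the unit disc.
\end{itemize}
\end{prop}

\begin{proof} The test functions below are lower semicontinuous, which suffices by monotone convergence.

i) By interpolation with $L^\infty$ it is enough to treat $p = 1/\rho$. Let $\phi(0) = 0$ and $\phi'(s) = \exp(-s^{-p})$ for $s>0$. Let $\Sigma$ be a convex curve containing the arc $\{(s,\phi(s) - 1/2) : 0 \leq s \leq 1/2\}$. Put $u_0 := \phi(1/2)$ and define $D$ on $(0,u_0)$ by
\begin{equation*}
D(\phi(s)) := \frac{\phi''(s)^{1/p}}{\phi'(s)} = (ps^{-p-1})^{1/p}\phi'(s)^{1/p-1}.
\end{equation*}
This function is decreasing, and
\begin{equation*}
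\int_0^{u_0} D(u)^{p'}\,\ud u = \int_0^{1/2} (ps^{-p-1})^{1/(p-1)}\,\ud s = \infty.
\end{equation*}
For large $R$ let $F(2u) := \min\{D(u),R\}^{p'-1}$ for $0<u<u_0$, with $F := 0$ elsewhere, and let $f(x) := \chi_{(-5,5)}(x_1)F(-x_2)$. Write $I_R := \int_0^{u_0}\min\{D,R\}^{p'}$, so that $\|f\|_p \lesssim I_R^{1/p}$. If $|x_1| \leq 1$ and $-1 \leq x_2 \leq -1/2$, the choice $t = -2x_2$ gives
\begin{equation*}
\M_\rho f(x) \gtrsim \int_0^{1/2} F(t\phi(s))\,\phi''(s)^{1/p}\,\ud s \geq \int_0^{u_0} F(2u)D(u)\,\ud u \geq I_R.
\end{equation*}
Since $I_R \to \infty$ as $R \to \infty$, the operator is unbounded.

ii) For small $\epsilon$ let $\Sigma$ bound the $\epsilon$-neighbourhood of $[-1/2,1/2]^2$. Each rounded corner has $\kappa^\rho\,\ud\sigma$ measure $\frac{\pi}{2}\epsilon^{1-\rho}$. Let $f$ be the characteristic function of $(-5,5)\times(-4\epsilon,4\epsilon)$. If $|x_1| \leq 1$ and $1/2 \leq x_2 \leq 1$, the choice $t = 2x_2$ gives $\M_\rho f(x) \gtrsim \epsilon^{1-\rho}$. A uniform bound would imply $\epsilon^{1-\rho} \lesssim_{p,\rho} \epsilon^{1/p}$, and hence $p \geq 1/(1-\rho)$.
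\end{proof}

Corollary \ref{powers} is therefore sharp when $\rho \leq 1/2$. When $\rho > 1/2$ it is sharp except possibly at the endpoint $p = 1/(1-\rho)$, which is not decided here. Taking products with a cube shows that the same restrictions apply to Theorem \ref{higher}.

Convexity cannot simply be dropped. The graphs of $\frac12 + \epsilon^2\sin(s/\epsilon)$ over $[-1,1]$ are bounded in $C^2$ and satisfy $\int|\kappa|^{1/2}\,\ud\sigma \gtrsim 1$, yet lie in strips of width $2\epsilon^2$. The test used in part ii) shows that they admit no uniform bound for any finite $p$.

\paragraph{4. Appendix: Local smoothing for $C^{1,1}$ curves.} It remains to prove Proposition \ref{smoothing}. The passage from decoupling to local smoothing is due to Wolff \cite{Wolff}. Only a weak decoupling inequality is required, but it must hold for $C^{1,1}$ cones with polynomial dependence on $N$, so a proof is included. It combines the $L^4$ argument of Fefferman \cite{Fefferman} and C\'ordoba \cite{Cordoba} with the iterated approximation of cones by cylinders introduced by Pramanik and Seeger \cite{PramanikSeeger}.

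Let $\psi$ be as in Proposition \ref{smoothing}. Its Legendre transform $\psi^*$ also satisfies $N^{-1} \leq (\psi^*)'' \leq N$. Write $v = v(\xi) := -\xi_1/\xi_2$.

\begin{lemma}\label{dec} Let $K \geq 2$ be an integer and $\vartheta := K^{-16}$. For integers $|j| \leq 5/\vartheta$, suppose $U_j \in L^2 \cap L^4(\R^3)$ has Fourier support in
\begin{equation}\label{plank}
\big\{ (\xi,\tau) : \lambda \lesssim |\xi_2| \lesssim \lambda,\quad |v - j\vartheta| \leq \vartheta,\quad |\tau - \xi_2\psi^*(v)| \lesssim N\lambda\vartheta^2 \big\}.
\end{equation}
Then
\begin{equation*}
\Big\|\sum_j U_j\Big\|_4 \lesssim N^8\vartheta^{-1/8}\Big(\sum_j \|U_j\|_4^2\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof} Use a smooth partition of unity in $\xi_2$ to split the sum into $O(K^2)$ parts, on each of which $|\xi_2/a - 1| \leq K^{-2}$ for some $a$ with $|a|$ comparable to $\lambda$. By the triangle inequality this costs a factor $O(K^2) = O(\vartheta^{-1/8})$. After rescaling one may assume $a = \lambda = 1$.

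For a $K$-adic interval $I$ put $U_I := \sum_{j\vartheta \in I}U_j$. Suppose $K\vartheta \leq |I| \leq 1$, and let $I'$ range over the $K$ children of $I$. It suffices to show
\begin{equation}\label{step}
\|U_I\|_4 \lesssim N^{1/2}\Big(\sum_{I'}\|U_{I'}\|_4^2\Big)^{1/2},
\end{equation}
since sixteen iterations of \eqref{step} give the lemma.

Fix $v_0 \in I$ and let $\Psi_0(u) := \psi^*(v_0+u) - \psi^*(v_0) - (\psi^*)'(v_0)u$. Consider the linear forms
\begin{equation*}
y := -\xi_1 - v_0\xi_2, \qquad z := \tau - \xi_2\psi^*(v_0) - y\,(\psi^*)'(v_0).
\end{equation*}
On the Fourier support of $U_I$ one has $y = \xi_2(v - v_0)$ and $z = \xi_2\Psi_0(v - v_0) + O(N\vartheta^2)$. Let $d := |I|/K \geq \vartheta$. Recall that $|\xi_2 - 1| \leq K^{-2}$, and that $|\Psi_0'(u)| \leq N|u|$. On the Fourier support of $U_{I'}$ it follows that
\begin{equation*}
\mathrm{dist}(v_0 + y, I') \lesssim d, \qquad |z - \Psi_0(y)| \lesssim Nd^2.
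\end{equation*}

Suppose the Fourier supports of $U_{I_1}U_{I_2}$ and $U_{I_3}U_{I_4}$ meet, where the $I_i$ are children of $I$. The four corresponding values of $y$ can be written as $c \pm a_1$ and $c \pm a_2$ with $a_1,a_2 \geq 0$. The function $R(a) := \Psi_0(c+a) + \Psi_0(c-a)$ then satisfies $|R(a_1) - R(a_2)| \lesssim Nd^2$. Since $R'(a) \geq 2a/N$ for $a \geq 0$,
\begin{equation*}
|a_1 - a_2|^2 \leq |a_1^2 - a_2^2| \leq N|R(a_1) - R(a_2)| \lesssim N^2d^2.
\end{equation*}
So for each pair $(I_1,I_2)$ there are $O(N^2)$ possible pairs $(I_3,I_4)$. By Plancherel's theorem,
\begin{equation*}
\|U_I\|_4^4 \lesssim N^2\sum_{I_1,I_2}\|U_{I_1}U_{I_2}\|_2^2 \leq N^2\Big(\sum_{I'}\|U_{I'}\|_4^2\Big)^2,
\end{equation*}
which is \eqref{step}.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{smoothing})] Let $h = \sum_\lambda h_\lambda$ be a standard inhomogeneous Littlewood--Paley decomposition. Let $P_\lambda$ be a smooth Fourier multiplier operator adapted to $D_\lambda$ with $P_\lambda h_\lambda = h_\lambda$. The partial sums converge boundedly to $h$ away from finitely many lines, and a line meets a dilate of the curve in at most two points. Hence $\A^w_\psi h = \sum_\lambda \A^w_\psi h_\lambda$ pointwise. The mean zero hypothesis gives $\|h_\lambda\|_4 \lesssim \min\{1,\lambda r\}\|h\|_4$. The proposition thus follows by summing the estimate
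\begin{equation}\label{freq}
\Big\|\sup_{1 \leq t \leq 2}|\A^w_\psi P_\lambda g|\Big\|_4 \lesssim N^9\log(2\lambda)\,(\lambda\delta)^{-1/32}\|g\|_4
\end{equation}
over $\lambda$, with $g = h_\lambda$.

Note that $|w| \leq N^{1/2}(\psi'')^{1/2}$. Interpolating \eqref{L2a} with the trivial $L^\infty$ bound and applying \eqref{bernstein}, the left-hand side of \eqref{freq} is $\lesssim (N\log(2\lambda))^{1/4}\|g\|_4$. This proves \eqref{freq} when $\lambda\delta < 2^{64}$. Otherwise put $K := \lfloor(\lambda\delta)^{1/64}\rfloor$ and $\vartheta := K^{-16}$, so that
\begin{equation*}
(\lambda\delta)^{-1/4} \leq \vartheta \lesssim (\lambda\delta)^{-1/4}, \qquad \lambda\vartheta^2 \geq 1.
\end{equation*}

Choose $0 \leq \zeta \in C_c^\infty((-1,1))$ whose integer translates sum to 1. For $|j| \leq 5/\vartheta$ let
\begin{equation*}
\zeta_j(\xi) := \zeta(v(\xi)/\vartheta - j), \qquad J_j := \{s \in [-1,1] : |\psi'(s) - j\vartheta| \leq 2\vartheta\}.
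\end{equation*}
The intervals $J_j$ have bounded overlap and length at most $4N\vartheta$. The convolution kernels of the operators $\zeta_j(D)P_\lambda$ are uniformly bounded in $L^1$. Decompose
\begin{equation*}
\A^w_\psi P_\lambda g = \sum_j V_j + V, \qquad V_j := \A^{w\chi_{J_j}}_\psi \zeta_j(D)P_\lambda g.
\end{equation*}

Consider first $U_j := bV_j$. By \eqref{L2a} and orthogonality, and by the length of $J_j$,
\begin{equation*}
\sum_j\|U_j\|_2^2 \lesssim N\lambda^{-1}\log(2\lambda)\|g\|_2^2, \qquad \sup_j\|U_j\|_\infty \lesssim N\vartheta\|g\|_\infty.
\end{equation*}
Interpolation gives $\sum_j\|U_j\|_4^4 \lesssim N^3\vartheta^2\lambda^{-1}\log(2\lambda)\|g\|_4^4$. If $s \in J_j$ and $\zeta_j(\xi) \neq 0$, then $|v - \psi'(s)| \leq 3\vartheta$ and so
\begin{equation*}
-\xi\cdot\Gamma(s) = \xi_2\big(vs - \psi(s)\big) = \xi_2\big(\psi^*(v) + O(N\vartheta^2)\big).
\end{equation*}
In view of \eqref{FT} and $\lambda\vartheta^2 \geq 1$, the Fourier support of $U_j$ lies in \eqref{plank}. Now \eqref{bernstein}, Lemma \ref{dec} and H\"older's inequality give
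\begin{align*}
\Big\|\sup_{1 \leq t \leq 2}\Big|\sum_jV_j\Big|\Big\|_4 &\lesssim \lambda^{1/4}N^8\vartheta^{-1/8}\vartheta^{-1/4}\Big(\sum_j\|U_j\|_4^4\Big)^{1/4} \\
&\lesssim N^9\log(2\lambda)\,\vartheta^{1/8}\|g\|_4,
\end{align*}
which is consistent with \eqref{freq}.

The remainder $V(\,\cdot\,,t)$ is obtained from $P_\lambda g$ by applying the multiplier
\begin{equation*}
\mathfrak{m}(\xi,t) := \int_{-1}^1 e^{-2\pi it\xi\cdot\Gamma(s)}\,w_\xi(s)\,\ud s, \qquad w_\xi := w\Big(1 - \sum_j\zeta_j(\xi)\chi_{J_j}\Big).
\end{equation*}
Fix $\xi \in D_\lambda$. The function $w_\xi$ is bounded by 1 and has total variation $O(1/\delta)$ on $[-1,1]$. It vanishes where $|\psi'(s) - v| < \vartheta$. It is therefore supported in at most two intervals on which $|\xi\cdot\Gamma'| \gtrsim \lambda\vartheta$, and on each of these both $\xi\cdot\Gamma$ and $|\xi\cdot\Gamma'|$ are monotone. Substituting $\tau = \xi\cdot\Gamma(s)$ on each interval shows that $\mathfrak{m}(\xi,t) = \hat F(t)$, where $F$ is supported in $\{|\tau| \lesssim \lambda\}$ and
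\begin{equation*}
\|F\|_\infty \lesssim (\lambda\vartheta)^{-1}, \qquad \mathrm{Var}\,F \lesssim (\lambda\vartheta\delta)^{-1}.
\end{equation*}
Since $|e^{\pi it/2} - 1| \geq 1$ for $1 \leq t \leq 2$, Plancherel's theorem gives
\begin{equation*}
\int_1^2|\mathfrak{m}(\xi,t)|^2\,\ud t \leq \|F(\,\cdot\, + 1/4) - F\|_2^2 \lesssim \|F\|_\infty\,\mathrm{Var}\,F \lesssim \lambda^{-1}(\lambda\delta)^{-1/2}.
\end{equation*}
The same argument applied to $\tau F(\tau)$ shows that $\lambda^{-1}\partial_t\mathfrak{m}$ obeys the same bound. Now use
\begin{equation*}
\sup_{1 \leq t \leq 2}|V|^2 \lesssim \int_1^2\big(\lambda|V|^2 + \lambda^{-1}|\partial_tV|^2\big)\,\ud t
\end{equation*}
and Plancherel's theorem in $x$ to obtain $\|\sup_{1 \leq t \leq 2}|V|\|_2 \lesssim (\lambda\delta)^{-1/4}\|g\|_2$. The bounded overlap of the $J_j$ gives $\|V\|_\infty \lesssim \|g\|_\infty$. Interpolating,
\begin{equation*}
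\Big\|\sup_{1 \leq t \leq 2}|V|\Big\|_4 \lesssim (\lambda\delta)^{-1/8}\|g\|_4,
\end{equation*}
and \eqref{freq} follows.
\end{proof}

\end{document}
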